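\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\roman{enumi})}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\bidim}{\mathsf{bidim}}
\newcommand{\ins}{\mathsf{in}}
\newcommand{\poly}{\mathbf{poly}}
\newcommand{\Oh}{\mathbf{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}

\title{Tight Bounds for the Linkage Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The algorithms of the Graph Minors Series of Robertson and Seymour rest on the
Vital Linkage Theorem: if $k$ disjoint paths cover a graph and no other disjoint
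paths join the same pairs of ends, then the treewidth of the graph is at most
$\ell(k)$. Cavallaro, Gorsky, Kreutzer, Thilikos, and Wiederrecht recently proved
that $\ell(k)\in 2^{\poly(k)}$, while the best known lower bound is
$2^{\Omega(k)}$.

We close this gap by showing that $\ell(k)\in 2^{\Theta(k^2)}$. In particular, the
bound $2^{\Oh(k)}$ known for planar graphs fails in general. If the terminals have
bidimensionality at most $b$, then the largest possible treewidth is
$2^{\Theta(\log k+\min\{b^4,k^2\})}$. As a consequence, treewidth
$2^{\Oh((k+d)^2)}$ forces an irrelevant vertex for the folio of detail $d$ on $k$
roots, and the dependence on $k$ is optimal. Our proof does not use the Graph
Minor Structure Theorem.
\end{abstract}

\section{Introduction}

The \textsc{$k$-Disjoint Paths} problem asks whether $k$ given pairs of vertices
can be joined by pairwise disjoint paths. Robertson and Seymour \cite{RS95} solved
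it in polynomial time for every fixed $k$ by deleting irrelevant vertices until
the treewidth is small. One structural function decides how far this reduction can
go. We determine that function up to a constant factor in the exponent.

\subsection{The Linkage Function}

A \emph{linkage} of \emph{order} $k$ is a set of $k$ disjoint paths. The ends of
the paths are its \emph{terminals}, and their pairing is its \emph{pattern}. A
linkage in $G$ is \emph{vital} if it covers $V(G)$ and is the only linkage in $G$
with its pattern. The \emph{Linkage Function} $\ell(k)$ is the largest treewidth
of a graph with a vital linkage of order at most $k$. Robertson and Seymour
\cite{RS09} proved that it is finite.

\paragraph{Earlier bounds.}
Kawarabayashi and Wollan \cite{KW10} found a shorter proof of finiteness, still
with a very large bound. For planar graphs, Adler et al.\ \cite{AKKLST17} obtained
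$2^{\Oh(k)}$, and a planar construction of Adler and Krause \cite{AK19} shows that
$2^{\Omega(k)}$ is necessary. Building on work of Geelen, Huynh, and Richter
\cite{GHR18}, Mazoit \cite{Maz13} proved the bound $2^{\Oh(k+g)}$ on surfaces of
Euler genus $g$.

The best bound for general graphs involves a second parameter. The
\emph{bidimensionality} $\bidim(G,T)$ of a set $T\subseteq V(G)$ is the largest
$b$ such that $G$ has a minor model of the $(b\times b)$-grid in which every
branch set meets $T$. Thus $\bidim(G,T)\le\sqrt{|T|}$. Let $\beta(k,b)$ be the
largest treewidth of a graph with a vital linkage of order at most $k$ whose
terminals have bidimensionality at most $b$.

\begin{proposition}[Cavallaro, Gorsky, Kreutzer, Thilikos, and Wiederrecht
\cite{CGKTW26}]\label{prop:old}
We have $\beta(k,b)\in\poly(k)\cdot2^{\poly(b)}$, and hence
$\ell(k)\in2^{\poly(k)}$.
\end{proposition}

In \cite{CGKTW26} the parameter $k$ counts terminals, which changes it by a factor
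of at most two. The polynomial in the exponent comes from the Local Structure
Theorem and has large degree, and the authors ask how far this degree can be
reduced. Later work \cite{COW26,TW26} quotes Proposition~\ref{prop:old} as the
current bound.

\subsection{Our results}

We show that the right degree is two in $k$ and four in $b$.

\begin{theorem}\label{thm:ell}
We have $\ell(k)\in2^{\Theta(k^2)}$.
\end{theorem}

\begin{theorem}\label{thm:beta}
We have $\beta(k,b)\in\poly(k)\cdot2^{\Oh(b^4)}$. More precisely, for all
$k,b\ge2$,
\[
\log\beta(k,b)\in\Theta\bigl(\log k+\min\{b^4,k^2\}\bigr).
\]
\end{theorem}

Theorem~\ref{thm:ell} is the case $b\ge\sqrt{2k}$ of Theorem~\ref{thm:beta}. The
lower bound is explicit: for every $m\ge1$ we find a vital linkage of order
$18m-6$ in a graph whose treewidth is at least the Fibonacci number $F_{3m^2}$.

\paragraph{Folios.}
Given roots $r_1,\dots,r_j$ in $G$, not necessarily distinct, a \emph{rooted
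minor} is a graph with roots $q_1,\dots,q_j$ that has a model in $G$ with $r_i$ in
the branch set of $q_i$. The \emph{$d$-folio} consists of the rooted minors with
at most $d$ edges and at most $d$ non-root vertices. Following \cite{CGKTW26}, a
vertex $v\notin R$ is \emph{strongly irrelevant} for the $(k,d)$-folio of $(G,R)$
if its deletion preserves the $d$-folio of every sequence of at most $k$ roots
from $R$. For $|R|\le k$, the threshold of \cite{CGKTW26} for the existence of
such a vertex is $2^{\poly(k+d)}$.

\begin{theorem}\label{thm:folio}
There is a constant $C$ such that, if $k\ge1$, $|R|\le k$, and
$\tw(G)\ge2^{C(k+d)^2}$, then some vertex is strongly irrelevant for the
$(k,d)$-folio of $(G,R)$. Already for $d=0$, every such threshold is in
$2^{\Omega(k^2)}$.
\end{theorem}

\subsection{Proof overview}

A graph with a vital linkage has no $K_t$-minor for some
$t\in\Oh(b^2)\subseteq\Oh(k)$. About $t^2$ well-separated crossings suffice to
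build such a minor. We show that each crossing or handle can multiply the
treewidth by a constant, and by no more.

\paragraph{Finding a clean grid.}
At a polynomial cost we first find a grid whose rows are subpaths of the linkage
and whose columns meet no other part of it. Inside a flat mesh the linkage either
runs in parallel for a long time, which gives the grid, or branches exponentially
often. In the second case a Ramsey-type argument builds the grid one row at a
time.

\paragraph{Counting bands.}
The rest of the linkage is now a matching on the ends of the rows, which we group
into bands of parallel arcs. Only $\Oh(t^2)$ bands can be very wide. A
permutation-group argument shows that all but few of the other bands lie in
stretches crossed by only $\Oh(t)$ arcs. The pumping argument of Robertson and
Seymour \cite[(2.5)]{RS09} bounds the length of such a stretch by
$2^{\Oh(t\log t)}$. In \cite{CGKTW26} it is applied to vortices of depth
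$\poly(t)$ instead. We finish with the strategy of Mazoit, paying a constant
factor for each wide band.

\paragraph{Crossings in place of terminals.}
In the construction of Adler and Krause each terminal pair doubles the width,
through tight crossing constraints of the kind used by Kratochv\'il and
Matou\v{s}ek \cite{KM91}. We let $\Theta(k^2)$ small crossing gadgets play the
role of the terminals. The difficulty is that gadgets of the same shape are
interchangeable. Three shapes turn out to be enough to force Fibonacci growth.

\subsection{Organisation}

Section~\ref{sec:prelim} collects our tools. Section~\ref{sec:clean} finds a clean
grid, Section~\ref{sec:outside} analyses its outside, and Section~\ref{sec:vital}
completes the upper bound. Section~\ref{sec:folio} treats folios.
Section~\ref{sec:lower} proves the lower bounds and can be read independently.

\section{Preliminaries}\label{sec:prelim}

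We identify a linkage with the union of its paths and write $[n]=\{1,\dots,n\}$.
Let $\LL$ be vital in $G$. Then $\LL$ has no \emph{chord}, that is, no edge
outside $\LL$ joins two vertices of the same path. Vitality is preserved by
deleting edges outside $\LL$, by contracting edges of $\LL$, and by passing to an
induced subgraph $H$ with the linkage $\LL\cap H$. In each case a second linkage
would lift to $G$.

\begin{observation}\label{obs:bramble}
If a graph has two families of $D+1$ pairwise disjoint connected subgraphs, and
each member of the first meets each member of the second, then its treewidth is at
least $D$.
\end{observation}

Indeed, the unions of one member from each family form a bramble of order at least
$D+1$ \cite{ST93}. The next lemma is well known, see \cite{RS09}.

\begin{lemma}\label{lem:sweep}
Let disjoint oriented paths $P_1,\dots,P_d$ cover a graph $H$. Suppose that they
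form the only linkage of order $d$ from the set of their first vertices to the set
of their last vertices. Then there are sets $Y_0,\dots,Y_r$, each with one vertex
on every path, such that
\begin{enumerate}
\item $Y_0$ consists of the first vertices and $Y_r$ of the last vertices,
\item $Y_i$ arises from $Y_{i-1}$ by moving one vertex one step forward, and
\item no edge joins a vertex before $Y_i$ to a vertex after $Y_i$.
\end{enumerate}
In particular, the sets $Y_{i-1}\cup Y_i$ form a path-decomposition of width at
most $d$.
\end{lemma}

\begin{proof}
Suppose that $Y_i=\{y_1,\dots,y_d\}$ satisfies iii). If some $y_a$ is not last and
has no neighbour after $Y_i$ except its successor, we move it. Otherwise every
$y_a$ that is not last has another neighbour after $Y_i$, say on $P_{f(a)}$. If
there is such a vertex, then $f$ has a cycle. For every $a$ on this cycle, follow
$P_a$ to $y_a$, step to the chosen neighbour, and continue along $P_{f(a)}$. This
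gives a second linkage.
\end{proof}

\paragraph{Clique-minors.}
We use the next two results in the form in which they are recalled in
\cite{CGKTW26}.

\begin{proposition}[Robertson and Seymour {\cite[(6.1)]{RS95}}]\label{prop:RS}
If $|Z|\le z$ and $G$ has a $K_t$-minor with $t\ge\lfloor5z/2\rfloor+3d^2+1$, then
some vertex outside $Z$ can be deleted without changing the $d$-folio of any
sequence of roots from $Z$.
\end{proposition}

\begin{proposition}[Protopapas, Thilikos, and Wiederrecht \cite{PTW25}]
\label{prop:PTW}
Let $T\subseteq V(G)$ and let $G$ have a $K_t$-model with
$t\ge\lfloor3s/2\rfloor+s$. Then either $G$ has a $K_s$-model whose branch sets
all meet $T$, or there is a set $S$ of fewer than $s$ vertices such that the
component of $G-S$ containing the branch sets disjoint from $S$ avoids $T$.
\end{proposition}

\begin{lemma}\label{lem:noclique}
If $G$ has a vital linkage $\LL$ with terminal set $T$ and $\bidim(G,T)\le b$,
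then $G$ has no $K_t$-minor for $t=4(b+1)^2$.
\end{lemma}

\begin{proof}
Otherwise apply Proposition~\ref{prop:PTW} with $s=(b+1)^2$. The first outcome
contradicts $\bidim(G,T)\le b$. In the second, let $B$ be the component. The graph
$G[V(B)\cup S]$ has a $K_{3s+1}$-minor and a vital linkage with all terminals in
$S$. This contradicts Proposition~\ref{prop:RS} with $d=0$.
\end{proof}

\paragraph{Flat meshes.}
An \emph{$r$-mesh} consists of $r$ disjoint horizontal and $r$ disjoint vertical
paths that cross as in a grid. We recall when it is \emph{flat} in a graph
\cite[Definition 6.1]{GSW25}. The graph is an edge-disjoint union of subgraphs,
each assigned to a disc in the sphere called a \emph{cell}. The cells meet only in
\emph{nodes} on their boundaries. The nodes are vertices, and the subgraph of a
cell meets the other subgraphs only in the nodes of that cell. All cells but one,
the \emph{vortex}, have at most three nodes. Every cycle of the mesh avoids the
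edges of the vortex and uses at least two cells, so it determines a simple closed
curve through its nodes, its \emph{trace}. The trace of the perimeter bounds a
disc that avoids the vortex and contains all nodes of the mesh.

The polynomial Grid Theorem \cite{CC16} and the Flat Mesh Theorem
\cite[Theorem 6.2]{GSW25} give the following.

\begin{proposition}\label{prop:flat}
For $t\ge5$ and $r\ge2$, every $K_t$-minor-free graph $G$ of treewidth at least
$\poly(t+r)$ has a set $A$ of fewer than $16t^3$ vertices and an $r$-mesh that is
flat in $G-A$.
\end{proposition}

\paragraph{Surfaces.}
A \emph{boundary path} in a surface is a simple curve that meets the boundary
exactly in its ends.

\begin{proposition}[Geelen, Huynh, and Richter {\cite[Theorem 2.6]{GHR18}}]
\label{prop:GHR}
Let $\gamma$ be a non-separating boundary path in a surface $\Sigma$. For every
finite family of disjoint boundary paths whose ends avoid $\gamma$, some
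homeomorphism of $\Sigma$ fixes the boundary pointwise and maps each path of the
family to a path that meets $\gamma$ at most twice.
\end{proposition}

\section{Finding a clean grid}\label{sec:clean}

Until the end of Section~\ref{sec:vital}, $\LL$ is a vital linkage of order at
most $k$ in $G$, its terminals have bidimensionality at most $b\ge1$, and
$t=4(b+1)^2$. By Lemma~\ref{lem:noclique}, $G$ has no $K_t$-minor.

\begin{definition}
A \emph{ladder} of \emph{width} $d$ and \emph{length} $m$ consists of a tree on
$[d]$ and disjoint oriented subpaths $P_1,\dots,P_d$ of $\LL$, each divided into
consecutive non-empty subpaths $P_a^1,\dots,P_a^m$. For every edge $aa'$ of the
tree and every $j\in[m]$, some edge of $G$ must join $P_a^j$ to $P_{a'}^j$. The
\emph{$j$th slice} is $\bigcup_aP_a^j$. If the tree is a path, the ladder is a
\emph{clean $(d\times m)$-grid} and the $P_a$ are its \emph{rows}.
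\end{definition}

\subsection{Growing a ladder}

\begin{lemma}\label{lem:ladder}
For all $D,m\ge1$ there is $\nu\in m\cdot2^{\poly(k+D)}$ such that, if $G$ has
$\nu$ disjoint connected subgraphs of treewidth at least $D$, then $G$ has a
ladder of width $D$ and length $m$.
\end{lemma}

\begin{proof}
Call these subgraphs \emph{windows}. For $d=1,\dots,D$ we construct a ladder of
width $d$ and assign distinct windows to its slices, so that each slice meets its
window. For $d=1$, cut up a path of $\LL$ that meets at least $\nu/k$ windows. It
suffices to increase a width $d<D$ by one while dividing the length by at most
$2^{\poly(k+D)}$.

\emph{A rigid run.}
Divide the ladder into $d!$ runs of consecutive slices, of almost equal lengths.
Suppose that the subgraph induced by each run has a second linkage from its first
to its last vertices. Each of these linkages permutes the $d$ paths, and two of
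the $d!+1$ initial products of these permutations coincide. Using the second
linkages on the runs in between contradicts vitality. So Lemma~\ref{lem:sweep}
applies to some run. Keep only this run and let $X$ be its vertex set. Then
$\tw(G[X])\le d$.

\emph{Edges leaving the run.}
Consider a set $Y_i$ from Lemma~\ref{lem:sweep}. If $aa'$ is a tree edge, then the
vertices of $Y_i$ on $P_a$ and $P_{a'}$ lie in equal or neighbouring slices.
Otherwise an edge of an intermediate slice would violate iii). So all of $Y_i$
lies within $d-1$ slices of its vertex on $P_1$.

Divide the run into blocks of $6d$ slices. In each block, take sets $Y_i$ and
$Y_{i'}$ whose vertices on $P_1$ lie in slices $d$ and $5d+1$ of the block. Both
sets lie in the block, and at least $2d+2$ slices lie strictly between them. The
window of one of these slices avoids $Y_i\cup Y_{i'}$. It is connected, and it has
a vertex outside $X$ because its treewidth exceeds $d$. Hence it contains an edge
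$xy$ with $x$ in the block and $y\notin X$. Different blocks give disjoint edges.

\emph{The new path.}
The linkage $\LL-X$ has at most $k+d$ paths. After losing a factor of $d(k+d)$, we
may assume that all vertices $x$ lie on one path $P_a$ and all vertices $y$ on one
path $P$ of $\LL-X$. Assume also that the number of edges $xy$ is even, and split
both paths at their medians. After reversing $P$ if necessary, at least a quarter
of the edges join the two first halves and equally many join the two second
halves.

If both groups contained two edges in opposite orders on $P_a$ and $P$, we could
swap the two paths at the first pair and swap them back at the second. This
contradicts vitality. So one group occurs in the same order on both paths. Merge
slices so that each contains one edge of this group, divide $P$ accordingly, and
attach $P$ as a leaf at $a$. Each new slice meets the window of its edge.
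\end{proof}

\subsection{Strands in a flat mesh}\label{sec:strands}

Consider a flat mesh as in Proposition~\ref{prop:flat} and a set $Q$ of vertices.
If the mesh is large enough, it contains $|Q|+1$ submeshes of order $2h+4$ side by
side. The traces of their perimeters bound disjoint discs. One of these discs,
$\Delta$, has no vertex of $Q$ in any of its cells. The inner layers of its
submesh are disjoint cycles $C_1,\dots,C_h$, numbered from the outside in, with
nested traces in the interior of $\Delta$. We call this a \emph{nest of depth $h$
avoiding $Q$}. It exists once $\tw(G)\ge\poly(t+h+|Q|)$.

A linkage $\PP$ is \emph{taut} on the nest if
\begin{enumerate}
\item no cell of $\Delta$ contains a terminal of $\PP$ or a neighbour of $A$ along
$\PP$, and
\item no subpath of a cycle $C_j$ without edges and inner vertices in $\PP$ joins
two vertices of the same path of $\PP$.
\end{enumerate}
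For a vital linkage, ii) just says that there is no chord.

Let $\PP$ be taut. In a cell of $\Delta$, the edges of $\PP$ form at most one path
between two nodes, and so do the edges of $C_1\cup\dots\cup C_h$. If both paths
exist, then by ii) their union consists of the first path and at most one further
path, which contains the third node and meets the first path only in its own ends.
So the union can be drawn in the cell without crossings. We obtain a plane drawing
of $\PP\cup C_1\cup\dots\cup C_h$ within $\Delta$, in which the cycles are still
nested.

Enlarge the disc bounded by $C_1$ slightly, without including new vertices, and
fix a point on its boundary off $\PP$. A \emph{strand} is a component of the
intersection of $\PP$ with this disc. Each strand $R$ splits the disc in two. Let
$\ins(R)$ be the open side that avoids the fixed point. These sides form a laminar
family. A strand that meets $C_j$ also meets $C_1,\dots,C_{j-1}$. The next lemma
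is a variant of nesting arguments in \cite{AKKLST17,CGKTW26}.

\begin{lemma}\label{lem:strands}
Let $R$ be a strand of a taut linkage.
\begin{enumerate}
\item If $R$ meets $C_j$ with $j\ge2$, then a strand in $\ins(R)$ meets $C_{j-1}$.
\item If $R$ meets $C_{2D+1}$, then $R\cup\ins(R)$ contains $D+1$ strands and one
subpath of each of $C_1,\dots,C_{D+1}$, such that each of these strands meets each
of these subpaths.
\end{enumerate}
\end{lemma}

\begin{proof}
The side $\ins(R)$ has points both inside and outside $C_{j-1}$. So $C_{j-1}$ has
a subpath through $\ins(R)$ with both ends on $R$. By tautness it has an inner
vertex on another strand, which proves i). For ii), apply i) $D$ times to get
$D+1$ nested strands that meet $C_{D+1}$. On each cycle take a minimal subpath
from the innermost strand to $R$. It meets all strands in between.
\end{proof}

\begin{theorem}\label{thm:clean}
If $w\ge t^2$ and $\tw(G)\ge\poly(k+w)$, then $G$ has a clean $(w\times3w)$-grid.
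\end{theorem}

\begin{proof}
Suppose not. Let $D=tw$, let $\nu$ be given by Lemma~\ref{lem:ladder} for $m=3w$,
and put
\[
u=w+3w(w+1),\qquad h=2D+1+u\lceil\log_2\nu\rceil\in\poly(k+w).
\]
Take a nest of depth $h$ avoiding the terminals and the neighbours of $A$ along
$\LL$. Then $\LL$ is taut.

We claim that, if a strand $R$ meets $C_{j+u}$, then $\ins(R)$ contains two
strands that meet $C_j$ and have disjoint sides. Otherwise the strands in
$R\cup\ins(R)$ that meet $C_j$ form a nested sequence $R=R_1,R_2,\dots$. By
Lemma~\ref{lem:strands} i), some $R_i$ with $i\ge w$ meets $C_{j+u-w+1}$. So each
of $C_j,\dots,C_{j+u-w}$ contains a path from $R_1$ to $R_w$ through the region
between them. As $\LL$ covers $G$, all vertices of these paths lie on
$R_1,\dots,R_w$.

Let $H$ be the plane graph formed by these paths and $R_1,\dots,R_w$, with the
strands oriented in parallel. By planarity, every linkage of order $w$ in $H$ from
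the first to the last vertices pairs them as the strands do. By vitality,
Lemma~\ref{lem:sweep} applies to $H$. Each of our more than $3w(w+1)$ disjoint
paths occupies an interval of bags, and each bag meets at most $w+1$ of them.
Hence $3w$ of them occupy disjoint intervals, and so they occur in the same order
on all strands. Each has an edge between $R_i$ and $R_{i+1}$ for every $i<w$. This
is a clean $(w\times3w)$-grid, and the claim follows.

Starting from a strand that meets $C_h$, the claim gives $\nu$ strands that meet
$C_{2D+1}$ and have disjoint sides. By Lemma~\ref{lem:strands} ii) and
Observation~\ref{obs:bramble}, we get $\nu$ disjoint connected subgraphs of
treewidth at least $D$. Lemma~\ref{lem:ladder} gives a ladder of width $tw$ and
length $3w$.

If its tree has $t$ leaves, take their paths as branch sets and connect each pair
through the non-leaf part of a separate slice. This is a $K_t$-minor. So the tree
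has fewer than $t$ leaves and therefore contains a path on $w$ vertices. This
gives a clean $(w\times3w)$-grid.
\end{proof}

\section{Outside a clean grid}\label{sec:outside}

Fix a clean $(w\times3w)$-grid. As $\LL$ has no chord, neighbouring rows lie on
different paths of $\LL$. Delete all edges outside $\LL$ that the grid does not
need, and all paths of $\LL$ that contain no row. Then contract edges of $\LL$
until $G$ consists of the ordinary $(w\times3w)$-grid and a matching $M$ on the
ends of its rows. The linkage is still vital, there is no $K_t$-minor, and the
bidimensionality of the terminals has not increased.

Draw the grid in a disc with the $2w$ ends of the rows, the \emph{points}, on the
boundary. The edges of $M$ are \emph{arcs}, and the unmatched points are the
terminals. Between two consecutive points lies a \emph{gap}. The \emph{top} and
\emph{bottom} gaps lie between the two ends of the first and of the last row. Let
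$N$ be the matching that pairs the two ends of each row. Note that
\begin{equation}\label{eq:adj}
\text{no arc joins two consecutive points.}
\end{equation}

A \emph{filling} is a plane graph in the disc that meets the boundary only in
vertices that are points.

\begin{lemma}\label{lem:routing}
There is a constant $\varepsilon>0$ such that the following hold.
\begin{enumerate}
\item If $N'$ is a non-crossing matching of some of the points and $N'\cup M$
contains a linkage with the pattern of $\LL$, then $N'=N$.
\item If a filling $F$ has at most $\varepsilon w$ vertices and edges, then $F$
together with the arcs between its vertices has a model in $G$ in which each point
of $F$ lies in its own branch set.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $r$ rows can be linked to any $r$ rows in an order-preserving way within $r+1$
columns. First shift the paths that move up, from the top down, and then the
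others, from the bottom up.

For i), route each pair of $N'$ with both ends on the left through the column
given by its nesting height, and likewise on the right. Route the other pairs by
shifting in the middle columns. This realises $N'$ by disjoint paths. The
resulting linkage must be $\LL$, so $N'=N$.

For ii), add a vertex adjacent to the left points of $F$ and a vertex adjacent to
its right points, and triangulate with these two on the outer face. Take a
visibility representation with these two as the extreme vertical segments
\cite{TT86}. It is a model of $F$ in a grid of linear height and width, with the
points linked to the left and right sides in the correct order. Place it in the
middle of our grid and shift rows on both sides.
\end{proof}

Put $p=10t^2\cdot3^{18t^2}$. For the rest of this section we assume that
$w\ge3p/\varepsilon$.

\subsection{Bands, ribbons, and holes}

A \emph{ribbon} is a set of arcs that joins points of one interval to points of a
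disjoint interval monotonically, either preserving or reversing the order. The
smallest such intervals are its \emph{ends}.

A gap is \emph{regular} if its two points are matched to consecutive points. A
maximal interval of matched points whose inner gaps are all regular is mapped by
$M$ monotonically onto another such interval. The two intervals differ by
\eqref{eq:adj}. The arcs between them form a \emph{band}. Thus the bands are
ribbons that partition $M$.

A \emph{pane} consists of two disjoint intervals, one with ends $x,y$ and one with
ends $x',y'$, where $xx'$ and $yy'$ are distinct arcs. Its \emph{inner points} are
the other points of these intervals, ordered cyclically along $x,y,y',x'$.

\begin{observation}\label{obs:pane}
Suppose that no inner point of a pane is a terminal, that inner points are matched
only to inner points, and that no two of their arcs interleave in the cyclic order
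of the pane. Then all gaps between $x$ and $y$ are regular.
\end{observation}

Indeed, an arc within one of the two intervals would lead to an innermost arc
violating \eqref{eq:adj}. So all arcs run between the two intervals, in order.

Given $n$ ribbons with pairwise disjoint ends, attach a strip to the disc along
the two ends of each ribbon, twisted or not as its arcs require. Call the
resulting surface $\Sigma$, and its boundary components \emph{holes}. The points
outside the ends of the ribbons lie on holes.

\begin{lemma}\label{lem:transfer}
Let $K$ be a graph with $m$ edges and no isolated vertices, drawn in $\Sigma$ so
that it meets the holes only in vertices of degree one that are points outside the
ends of the ribbons. Suppose that the $i$th ribbon has at least $3^im$ arcs for
every $i$. Then there is a filling with at most $3^nm$ edges which, together with
at most $2\cdot3^{i-1}m$ arcs of the $i$th ribbon for every $i$, forms a
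subdivision of $K$ with the same vertices on the holes.
\end{lemma}

\begin{proof}
Remove a small disc around each interior vertex of $K$, so that the edges become
disjoint boundary paths. Let $\gamma_i$ be a path across the $i$th strip. Apply
Proposition~\ref{prop:GHR} to $\gamma_1$ and cut along $\gamma_1$. This leaves at
most $3m$ paths, and $\gamma_2$ is still non-separating. Continue in this way. The
homeomorphisms fix all boundaries, so we can glue back and obtain a drawing of $K$
that crosses $\gamma_i$ at most $2\cdot3^{i-1}m$ times. Stretch a narrow
neighbourhood of $\gamma_i$ over the whole strip. Then $K$ meets the strip in
parallel curves, which we may take to be arcs of the ribbon.
\end{proof}

A \emph{cross} on a hole is a pair of arcs whose four ends interleave on that
hole. A \emph{jump} is an arc between two different holes. A hole is \emph{busy}
if it has a terminal, a cross, or an end of a jump.

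\begin{lemma}\label{lem:busy}
Suppose that $n\le18t^2$ and that every ribbon has at least $p$ arcs. Then
$\Sigma$ has Euler genus less than $t^2$ and fewer than $5t^2$ busy holes.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:transfer} and~\ref{lem:routing} ii), every graph with at most
$10t^2$ edges drawn as in Lemma~\ref{lem:transfer}, together with the arcs between
its boundary vertices, is a minor of $G$, with its terminals preserved. All graphs
below are this small. We also use that any disjoint discs in a connected surface
can be moved onto any other equally many, in any order. So we may place holes
wherever we like in a plane picture, up to reflecting their boundaries.

A surface of Euler genus at least $t^2$ has $\binom t2$ handles, so $K_t$ embeds
in it. This proves the first assertion.

Suppose that $(b+1)^2$ holes have terminals. Draw the grid of order $b+1$, place
one of these holes next to each vertex, and join that vertex to the terminal. This
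contradicts the bound on the bidimensionality.

Suppose that $t^2$ holes have crosses. Place them at the crossings of $t$
horizontal and $t$ vertical curves, and lead the two curves through the two arcs
of the cross. Next to each hole, add an edge between the two curves. This gives a
$K_{t,t}$-minor and hence a $K_t$-minor.

Suppose that $3t^2$ holes have ends of jumps, and choose one jump at each. A graph
oriented with out-degrees at most one is $3$-colourable. So we can select $t^2$ of
the holes such that their jumps lead to unselected holes. Draw a path that runs
around these unselected holes in turn, and attach the far ends of the $t^2$ jumps
to it by edges. Cut it into $t$ subpaths with $t$ jumps each. Elsewhere draw $t$
more disjoint paths. Place the selected holes so that the $i$th of these paths can
be attached to the $i$th jump of every subpath. Again we obtain a $K_{t,t}$-minor.

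So there are fewer than $(b+1)^2+t^2+3t^2\le5t^2$ busy holes.
\end{proof}

\begin{lemma}\label{lem:wide}
Fewer than $18t^2$ bands have at least $p$ arcs.
\end{lemma}

\begin{proof}
Otherwise form $\Sigma$ from $n=18t^2$ such bands. Their ends leave $2n$ arcs of
the boundary circle, which we call \emph{corners}. Every hole alternates between
corners and sides of strips. A hole that is not busy has at least three corners.
Indeed, with one corner it would contain an innermost arc violating
\eqref{eq:adj}, or be bounded by one. With two corners it would be a pane, and
Observation~\ref{obs:pane} would contradict the maximality of a band.

If $\Sigma$ has Euler genus $g$, then it has $n+1-g$ holes. By
Lemma~\ref{lem:busy}, more than $n-6t^2$ of them are not busy. Hence
$2n>3(n-6t^2)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:two}
There is $\mu\in2^{\Oh(t^2)}$ such that the arcs between any two disjoint
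intervals belong to at most $\mu$ bands.
\end{lemma}

\begin{proof}
Let $q=5t^2$ and $\mu=((q+1)^2p+2q)^2$. Suppose that there are more bands, and
choose one arc between the intervals from each. By the Erd\H{o}s--Szekeres
theorem, $\sqrt\mu$ of these arcs form a ribbon. Divide it into $q+1$ consecutive
groups of $(q+1)p$ arcs, separated by $q$ pairs of arcs.

The two arcs of a pair lie in different bands. By Observation~\ref{obs:pane},
their pane has a terminal, two interleaving arcs, or an arc that leaves it. In the
last case, mark the outer end of one such arc. Each group contains $p$ consecutive
arcs forming a ribbon whose ends contain no marked point.

Form $\Sigma$ from these $q+1$ ribbons. The $q$ panes lie on distinct holes, and
all these holes are busy. For this, note that an arc leaving a pane is either a
jump or forms a cross with one of the two arcs bounding the pane. This contradicts
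Lemma~\ref{lem:busy}.
\end{proof}

\subsection{Permuting lanes}

Order the points linearly, starting at the top gap. Each arc then has an
\emph{opening} and a \emph{closing} end, and it \emph{passes over} the gaps
between them. A \emph{site} is a set of $t$ arcs passing over a common gap, such
that the last opening end and the first closing end belong to different arcs. Its
\emph{span} is the smallest interval containing all its ends.

\begin{lemma}\label{lem:sites}
There are no $t^2\cdot t!$ sites with pairwise disjoint spans.
\end{lemma}

\begin{proof}
Suppose otherwise. Draw $t$ parallel \emph{lanes} along the boundary of the disc,
with lane $1$ closest to it. Fix a site and $j$ with $2\le j\le t$. Choose $j$ of
its arcs, including those with the last opening end and the first closing end. For
$i\le j$, lead lane $i$ to the $i$th opening end, and resume it from the $i$th
last closing end. This creates no crossings in the disc. The chosen arcs apply a
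permutation $\sigma_j$ to the lanes that moves $j$ and fixes all $i>j$.

By induction, $\sigma_2,\dots,\sigma_j$ generate the symmetric group on $[j]$,
since they act transitively on $[j]$ and generate the stabiliser of $j$. The lanes
may also bypass a site. Hence the set of permutations that can be realised grows
with every site until it is the whole symmetric group. So any $t!$ consecutive
sites realise every permutation.

For each pair among the $t$ resulting paths, use $t!$ sites to bring the pair onto
lanes $1$ and $2$, and add an edge between these lanes. This filling has at most
$p$ vertices and edges. By Lemma~\ref{lem:routing} ii), $G$ has a $K_t$-minor.
\end{proof}

\subsection{Counting bands}

\begin{lemma}\label{lem:bands}
There are at most $k\cdot2^{\Oh(t^2)}$ bands.
\end{lemma}

\begin{proof}
\emph{Pieces.}
By Lemma~\ref{lem:sites}, some set of fewer than $t^2\cdot t!$ points meets the
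span of every site. Let each of these points and each terminal be a \emph{piece}
on its own. Split the remaining points into maximal intervals that do not contain
the top or bottom gap, and call these pieces too. There are
$z\in\Oh(k+t^2\cdot t!)$ pieces, and none contains a site. An arc is \emph{short}
if its ends lie in one piece. By Lemma~\ref{lem:two}, at most $z\mu$ bands contain
an arc that is not short. We \emph{list} these bands.

\emph{Thin points.}
Let $J$ be a maximal interval within a piece that avoids the terminals and the
listed bands. There are at most $z+2z\mu$ such intervals. Write $J=J^-J^0J^+$,
where $J^-$ is the longest initial run of closing ends and $J^+$ is the longest
final run of opening ends. All arcs at $J^-$ lead to points before $J$, and all
arcs at $J^+$ lead to points after $J$. So they belong to at most $2\mu$ bands,
which we also list, for every $J$. Call the points \emph{thin} that are neither
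terminals nor in listed bands. Every thin point lies in some $J^0$.

We claim that
\begin{equation}\label{eq:depth}
\text{fewer than $t$ short arcs pass over any gap next to a thin point.}
\end{equation}
The interval $J^0$ starts with an opening end and finishes with a closing end. So,
among the gaps next to its points, the number of short arcs is largest at a gap
between an opening end and a subsequent closing end. By \eqref{eq:adj} these ends
belong to different arcs. If $t$ short arcs passed over this gap, the piece would
contain a site. This proves \eqref{eq:depth}.

Let $Z$ be the set of gaps that bound a piece or an end of a listed band. Both
$|Z|$ and the number of listed bands are in
$\Oh(z\mu^2)\subseteq k\cdot2^{\Oh(t^2)}$. It remains to bound the number of thin
points.

\emph{Threads.}
From a thin point $x$, follow $\LL$, beginning with the row of $x$, to the next
thin point or terminal $x'$. Call this path the \emph{thread} of $x$. We follow
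gaps in the same way. Start at a gap outside $Z$ between two thin points, and pass
alternately to the opposite gap of the two rows and to the opposite gap of a
listed band. Stop on reaching a gap in $Z$ or a gap between two thin points.

These steps are reversible, so at most $2|Z|$ starting gaps lead to $Z$. Cutting
at these gaps and at $Z$ divides the thin points into at most $3|Z|$ intervals.
Let $I=\{x_1,\dots,x_n\}$ be one of them, in order, with $n\ge2$. Then
$I'=\{x_1',\dots,x_n'\}$ is also an interval of thin points within a piece, in
this or the reverse order.

The intervals $I$ and $I'$ are disjoint. Otherwise the map $x\mapsto x'$, which
has no fixed point, would reverse a subinterval of $I$ and so exchange two
consecutive points. Then two neighbouring rows would lie on one path of $\LL$. We
finish the proof by showing that $n\in2^{\Oh(t\log t)}$.

\emph{Pumping.}
Call a point of $I$ or $I'$ an \emph{exit} if its arc leaves that interval. By
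\eqref{eq:depth} there are fewer than $4t$ exits. So some run of at least
$n/(4t)-1$ consecutive indices $i$ has no exit among its points $x_i,x_i'$. Let
$E_i$ be the set of arcs between $\{x_1,\dots,x_i\}$ and $\{x_{i+1},\dots,x_n\}$,
and define $E_i'$ likewise in $I'$. Both sets have fewer than $t$ arcs. If the run
has more than $t^2(6t)!$ indices, we can select $(6t)!+1$ of them with the same
pair $(|E_i|,|E_i'|)$.

Let $i<j$ be successive selected indices. The interval $\{x_{i+1},\dots,x_j\}$
contains one end of each arc of $E_i\setminus E_j$ and one end of each arc of
$E_j\setminus E_i$. The two kinds are equally numerous. Join them by a
non-crossing matching, repeatedly pairing two neighbouring points of different
kinds. This defines a bijection from $E_i$ to $E_j$ that fixes $E_i\cap E_j$. Do
the same in $I'$. Use these bijections to label the arcs of $E_i\cup E_i'$
consistently for all selected $i$.

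Let $\LL_i$ be the union of the threads of $x_1,\dots,x_i$, the arcs within
$\{x_1,\dots,x_i\}$, and the arcs within $\{x_1',\dots,x_i'\}$. Its paths end in
exits, which are the same for all selected $i$, and in ends of labelled arcs. So
$\LL_i$ defines a pairing of a fixed set of fewer than $6t$ exits and labels. Two
selected indices $i<j$ define the same pairing.

Remove from $N$ all rows on the threads of $x_{i+1},\dots,x_j$, and add the
matchings chosen between $i$ and $j$. The result $N'$ is non-crossing, because the
new pairs lie in two intervals that contain no end of a remaining row. Extended
through these pairs, $\LL_i$ joins the exits and the arcs of $E_j\cup E_j'$
exactly as $\LL_j$ does. So $N'\cup M$ contains a linkage with the pattern of
$\LL$. But $N'$ lacks the row of $x_j$, contrary to Lemma~\ref{lem:routing} i).
\end{proof}

\section{The Vital Linkage Theorem}\label{sec:vital}

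The last step follows Mazoit \cite{Maz13}. It is short here, since
Lemma~\ref{lem:routing} realises every non-crossing matching.

\begin{theorem}\label{thm:width}
If $G$ has a clean $(w\times3w)$-grid, then $w\le k\cdot2^{\Oh(t^2)}$.
\end{theorem}

\begin{proof}
We may assume that $w\ge3p/\varepsilon$ and use the setting of
Section~\ref{sec:outside}. Let $B_1,\dots,B_n$ be the bands with at least $p$
arcs, and let $w_1\le\dots\le w_n$ be their sizes. By Lemma~\ref{lem:wide},
$n<18t^2$. Let $S_0$ be the number of points outside these bands. By
Lemma~\ref{lem:bands}, $1\le S_0\le k\cdot2^{\Oh(t^2)}$. Put
$S_j=S_0+w_1+\dots+w_j$. As $w\le S_n$, it suffices to show that $S_n\le6^nS_0$.

Suppose not, and let $j$ be the largest index that minimises $S_j/6^j$. Then
$j<n$, and for all $i\in[n-j]$ we have
\[
i\,w_{j+i}\ge S_{j+i}-S_j>(6^i-1)S_j\ge i\,3^iS_j .
\]
Form $\Sigma$ from $B_{j+1},\dots,B_n$. The rows and the arcs of these bands form
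at most $S_j$ disjoint paths in $\Sigma$, whose ends are the points outside these
bands. Apply Lemma~\ref{lem:transfer}, regarding each path as one edge. We obtain
a non-crossing matching $N'$ which, with arcs of these bands, joins the same pairs
of points but misses an arc of $B_{j+1}$. So $N'\ne N$, and $N'\cup M$ contains a
linkage with the pattern of $\LL$. This contradicts Lemma~\ref{lem:routing} i).
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:ell}
and~\ref{thm:beta}]
Theorems~\ref{thm:clean} and~\ref{thm:width} give
$\tw(G)\le\poly(k)\cdot2^{\Oh(t^2)}$ with $t=4(b+1)^2$. There are at most $2k$
terminals, so we may always take $b\le\sqrt{2k}$.
\end{proof}

\section{Irrelevant vertices for folios}\label{sec:folio}

We combine the usual passage from vital linkages to irrelevant vertices
\cite{RS12,CGKTW26} with a counting argument.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:folio}]
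By Proposition~\ref{prop:RS} we may assume that $G$ has no $K_t$-minor for
$t=3k+3d^2+5$. Take a flat mesh in $G-A$ from Proposition~\ref{prop:flat}.

There are $2^{\Oh((k+d)^2)}$ pairs consisting of a sequence of roots and a member
of its $d$-folio. For each pair fix a minimal model, formed by a tree for each
branch set and one edge for each edge of the minor. Let $B$ consist of its roots,
the ends of those edges, and its vertices of degree other than two. Then
$|B|\in\Oh(k+d)$, and deleting $B$ from the model leaves a linkage $\PP$ of order
at most $s\in\Oh(k+d)$. Every linkage in $G-B$ with the pattern of $\PP$ gives a
model again.

Let $Q$ consist of $R$ and, for all pairs, the set $B$, the terminals of $\PP$,
and the neighbours of $A$ along $\PP$. Put $D=\ell(s)+1$ and $h=2D+1$. If $C$ is
large enough, there is a nest $C_1,\dots,C_{h+1}$ avoiding $Q$. We show that any
node $v$ of $C_{h+1}$ is strongly irrelevant.

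Fix a pair. Among the linkages in $\PP\cup C_1\cup\dots\cup C_{h+1}$ with the
pattern of $\PP$, choose $\PP'$ with the fewest edges outside the cycles. Suppose
that $\PP'$ contains $v$. Then the path through $v$ meets every $C_j$ with
$j\le h$ both before and after $v$, so $\PP'\cap C_j$ is not a single path. Hence
a shortcut along $C_j$ would save an edge outside the cycles. So $\PP'$ is taut on
$C_1,\dots,C_h$. By Lemma~\ref{lem:strands} ii), it has $D+1$ strands that each
meet all of $C_1,\dots,C_{D+1}$.

In $\PP'\cup C_1\cup\dots\cup C_{h+1}$, contract all edges of the cycles that lie
in $\PP'$. Then repeatedly contract an edge of a cycle at a vertex outside $\PP'$.
The image of $\PP'$ covers the resulting graph. By the choice of $\PP'$, every
linkage with the same pattern uses all its edges, so it is vital. The strands stay
disjoint, as do the cycles. By Observation~\ref{obs:bramble} the treewidth is at
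least $D>\ell(s)$, a contradiction. So $\PP'$ avoids $v$.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For every $m\ge1$ there is a graph of treewidth at least $F_{3m^2}$ with a vital
linkage of order $18m-6$.
\end{theorem}

\subsection{A pattern that needs every crossing}

Take a square slightly larger than $[1,m]^2$. Draw the $m$ horizontal lines, the
$m$ vertical lines, and the $2m-1$ diagonals of slope one through its lattice
points. For $c\in\{1,2,3\}$, replace each diagonal by $c$ close parallel copies in
general position, and call the result \emph{cluster $c$}.

All crossings lie in small discs around the lattice points. We call such a disc a
\emph{$c$-gadget}. It contains $c+2$ \emph{wires}: two wires that cross each
other, and $c$ parallel wires that cross both. So it has $2c+1$ crossings. The
ends of its wires are its \emph{legs}.

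Place the three clusters side by side in a disc $\Delta$, so that their ends form
three consecutive intervals of the boundary, in clockwise order. The ends are the
terminals of a pattern $\tau$ with
\[
\textstyle\sum_{c=1}^3\bigl(2m+c(2m-1)\bigr)=18m-6
\]
pairs. Each pair has a cluster and a direction. Two pairs interleave only if they
have the same cluster and different directions. Cluster $c$ has $(2c+1)m^2$
interleaving pairs of pairs, of which $m^2$ are horizontal--vertical.

A \emph{drawing} consists of $m^2$ $c$-gadgets for each $c$, placed disjointly
anywhere in the interior of $\Delta$, and curves joining the pairs of $\tau$. The
curves pass through gadgets only along wires, use each wire at most once, and are
simple and disjoint outside the gadgets.

\begin{lemma}\label{lem:drawing}
In every drawing, all wires are used and no curve crosses itself. Two curves cross
once if their ends interleave, and never otherwise. The wires of a $c$-gadget lie
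on $c+2$ distinct curves of cluster $c$, and no two of these curves cross outside
that gadget.
\end{lemma}

\begin{proof}
Curves with interleaving ends must cross, and the gadgets offer exactly as many
crossings as this requires. This proves the first two sentences.

In a gadget, the two single wires and any one parallel wire lie on three pairwise
crossing curves. These belong to one cluster and have three different directions.
So the parallel wires lie on curves of one direction, which never cross. They lie
on distinct curves, as no two curves cross twice.

In particular, every gadget has a horizontal--vertical crossing. There are $3m^2$
such crossings and $3m^2$ gadgets, so each cluster uses exactly $m^2$ gadgets.
Cluster $3$ needs $7m^2$ crossings and therefore uses all $3$-gadgets. Cluster $2$
needs $5m^2$ and therefore uses all $2$-gadgets.
\end{proof}

\subsection{Cutting greedily}

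Let $n=3m^2$, and read the indices of clusters and gadgets modulo $3$. Given a
drawing, a \emph{cut system} is a sequence $\gamma_1,\dots,\gamma_n$ defined as
follows. Put $\Delta_0=\Delta$. The cut $\gamma_j$ is a simple curve in
$\Delta_{j-1}$. It starts on the boundary immediately after the last terminal of
cluster $j$, in clockwise order, and ends between two legs of a $(j+2)$-gadget. It
otherwise avoids the boundary and the gadgets, and it crosses the curves
transversally. Its \emph{length} is the number of these crossings. The disc
$\Delta_j$ is obtained by slitting $\Delta_{j-1}$ along $\gamma_j$ and removing
the interior of that gadget.

Every initial part of a cut system can be completed. A drawing with a cut system
is \emph{optimal} if its sequence of lengths is lexicographically smallest over
all drawings and all cut systems.

The pieces of the curves in $\Delta_j$ are its \emph{segments}. A segment is
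\emph{loaded} if it passes through a remaining gadget. By Lemma~\ref{lem:drawing},
two segments cross exactly when their ends interleave.

\begin{lemma}\label{lem:invariant}
Consider an optimal drawing with cut system, and let $0\le j\le n$. The ends of
the segments of $\Delta_j$ split, in clockwise order, into possibly empty
intervals
\[
I,\ U_1,\ J,\ U_2,\ K,\ V_2,\ X,\ V_1
\]
with the following properties.
\begin{enumerate}
\item The intervals $I,J,K$ end with the last terminals of clusters $j+1,j+2,j+3$.
Every loaded segment of one of these clusters has an end in the corresponding
interval.
\item For $i=1,2$, every segment with an end in $U_i\cup V_i$ is unloaded and
joins $U_i$ to $V_i$.
\item The segments with an end in $X$ have their other end in $J$, and no two of
them cross.
\item Every other segment has both ends in one of $I,J,K$.
\end{enumerate}
If $j\ge1$, then $\gamma_j$ crosses no segment of $\Delta_{j-1}$ twice, and $V_2$
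lies on one side of $\gamma_j$. If $j\ge2$, then $|U_2|\ge F_j$.
\end{lemma}

\begin{proof}
For $j=0$, let $I,J,K$ be the terminals of the three clusters. Suppose that the
intervals exist for some $j<n$, and put $\gamma=\gamma_{j+1}$. By optimality,
$\gamma$ is a shortest curve from the end of $I$ to a remaining gadget of cluster
$j+3$.

No segment leaves $K$. So some curve $\eta$, disjoint from all segments and
gadgets, cuts off $K$ together with its segments. The gadgets behind $\eta$ are
exactly the remaining gadgets of cluster $j+3$. A similar curve cuts off $I$.

The segments ending in $V_1\cup X\cup V_2$ are disjoint, and each separates the
start of $\gamma$ from $\eta$. We can reach $\eta$ by crossing each of them once
and nothing else: go around $I$, and then follow the boundary past $V_1$, $X$, and
$V_2$. Hence $\gamma$ makes exactly these crossings, in this order, up to its last
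point on $\eta$. After that it crosses no loaded segment, since it could follow
the first such segment to a gadget instead. It crosses no unloaded segment twice,
since it could take a shortcut along it.

These four groups of crossings give intervals $A_1,A_X,A_2,A_K$ on the first side
of the slit, and $B_1,B_X,B_2,B_K$ on the second. Let $Z$ be the set of legs of
the removed gadget. The clockwise order on $\Delta_{j+1}$ is
\[
I,\ A_1,A_X,A_2,A_K,\ Z,\ B_K,B_2,B_X,B_1,\ U_1,\ J,\ U_2,\ K,\ V_2,\ X,\ V_1 .
\]
The new segments join $A_1,A_X,A_2$ to $V_1,X,V_2$, respectively, and
$B_1,B_X,B_2$ to $U_1,J,U_2$, respectively. Those ending in $A_K\cup Z\cup B_K$
lead to $K$. Define
\[
\begin{aligned}
I'&=B_XB_1U_1J, & U_1'&=U_2, & J'&=K, & U_2'&=V_2XV_1,\\
K'&=I, & V_2'&=A_1A_XA_2, & X'&=A_KZB_K, & V_1'&=B_2 .
\end{aligned}
\]
These intervals occur in the required order. Two points remain to be checked.

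First, the segments from $A_X$ to $X$ are unloaded. Otherwise one of them would
cross a segment of cluster $j+2$. By iii), that segment is not part of a former
segment ending in $X$, so it has both ends in $J$. But then the ends of the two
segments do not interleave.

Second, the segments ending in $X'$ are halves of unloaded segments or of segments
through the removed gadget. By Lemma~\ref{lem:drawing}, no two of them cross. So
i)--iv) hold for $j+1$.

Finally, $|U_1'|=|U_2|$, $|U_2'|=|U_1|+|X|+|U_2|$, and $|X'|\ge|Z|\ge6$. Writing
$w_j$ for the size of $U_2$ in $\Delta_j$, we get $w_0=w_1=0$ and
$w_j\ge w_{j-1}+w_{j-2}+6$ for $j\ge2$. Hence $w_j\ge F_j$ for $j\ge2$.
\end{proof}

\subsection{The graph}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix an optimal drawing with cut system. Place vertices at the terminals, at the
legs, and where cuts cross curves. This turns the curves into a linkage $\LL$ with
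pattern $\tau$. In $\Delta_n$, the intervals $U_2$ and $V_2$ are joined by
$w\ge F_n$ consecutive parallel segments. Subdivide each of them $w$ times, and
add edges between neighbouring segments so that the new vertices form a
$(w\times w)$-grid. The resulting graph $G$ has treewidth at least $w$ and is
covered by $\LL$. It is drawn in $\Delta$ with crossings only inside gadgets.

Let $\LL'$ be any linkage in $G$ with pattern $\tau$. It is a drawing with the
same gadgets, and the same cuts form a cut system for it. No cut has become
longer. By optimality, no cut has become shorter either, and the new pair is
optimal. So $\LL'$ uses every vertex on a cut and, by Lemma~\ref{lem:drawing},
every wire. All vertices outside the grid have degree at most two. Hence $\LL'$
contains every edge outside the grid, and it links the points of $U_2\cup V_2$ in
pairs through the grid.

No two points of $V_2$ are linked in this way. Otherwise $\gamma_n$ would cross a
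segment of $\LL'$ in $\Delta_{n-1}$ twice, contrary to Lemma~\ref{lem:invariant}.
So $w$ disjoint paths cross the grid from one side to the other. Each column has
only $w$ vertices, so no edge of a column is used. Thus $\LL'=\LL$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:ell},
\ref{thm:beta}, and~\ref{thm:folio}]
Theorem~\ref{thm:lower} gives $\ell(k)\in2^{\Omega(k^2)}$. In a graph with a vital
linkage, no vertex is irrelevant for the $0$-folio of the terminals. This gives
the lower bound in Theorem~\ref{thm:folio}.

If $18m-6\le\min\{k,b^2/2\}$, then our graph has at most $b^2$ terminals, so their
bidimensionality is at most $b$. Hence
$\beta(k,b)\in2^{\Omega(\min\{b^4,k^2\})}$. Finally, the rows of the
$(k\times k)$-grid form a vital linkage whose terminals lie on the outer face.
Every minor rooted on these terminals is outerplanar, and the $(3\times3)$-grid is
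not. So $\beta(k,b)\ge k$ for all $k,b\ge2$.
\end{proof}

\section{Conclusion}

The logarithm of the Linkage Function has the order of the number of crossings
needed to realise an arbitrary pattern of $k$ paths. Three questions remain.

\paragraph{The constant in the exponent.}
Our construction gives
$\log_2\ell(k)\ge(1-o(1))\frac{k^2}{108}\log_2\frac{1+\sqrt5}{2}$. We have not
optimised either bound. Does $\log\ell(k)/k^2$ converge?

\paragraph{The polynomial factor.}
Theorem~\ref{thm:width} is linear in $k$, and a higher power of $k$ enters only
through Theorem~\ref{thm:clean}. Is $\beta(k,b)\in k\cdot2^{\Oh(b^4)}$?

\paragraph{Folios with many possible roots.}
The folio theorem of \cite{CGKTW26} allows an arbitrarily large set $R$ of
bidimensionality at most $b$, and it is algorithmic. Our lower bound shows that
its threshold must be in $2^{\Omega(\min\{b^4,k^2\})}$. Our upper bound in
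Theorem~\ref{thm:folio} assumes $|R|\le k$ and only asserts existence. We also do
not know the optimal dependence on $d$.

\end{document}
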